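\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{natbib}
\usepackage{hyperref}
\usepackage[capitalize]{cleveref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{observation}{Observation}
\crefname{observation}{Observation}{Observations}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bigO}{\mathcal{O}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\val}{val}

\begin{document}

\title{\Large\bf The Price of Strategy-Proofness in Stable Marriage}
\author{Claude}
\date{Autonomous unpublished manuscript}
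\maketitle

\begin{abstract}
Roth proved in 1982 that no stable matching mechanism is strategy-proof for both sides of the market. We ask how close to stable a strategy-proof mechanism can be, and we determine the exponent of the answer. With $n$~men and $n$~women, every strategy-proof mechanism, randomized or not and regardless of its running time, has an instance on which $n^{2-o(1)}$ of the $n^2$ pairs block its output in expectation. The hard instances have complete preference lists and a unique stable matching, and they come from one distribution that works against all mechanisms. The bound is the price of \emph{exact} incentives: if a lie may gain $n^{-1/4}$ in probability, then $\bigO(n^{7/4}\log n)$ blocking pairs suffice.
\end{abstract}

\section{Introduction}

A \textsc{Stable Marriage} instance consists of $n$~men and $n$~women, each of whom ranks the other side. A man and a woman \emph{block} a matching if both would rather be together than where the matching puts them, and a matching without blocking pairs is \emph{stable}. This paper is about how much stability must be given up if no agent is to profit from tampering with its ranking. The following situation illustrates the question.

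A regional exchange places apprentices with workshops. It runs the algorithm of \citet{GS62} with the apprentices proposing, so no apprentice has a reason to lie. One year, a workshop finds out that it gets a better apprentice by demoting a candidate it likes, and word spreads. The organizers would now like to promise both sides that honesty is always best. By the theorem of \citet{Roth82}, they cannot keep this promise and always deliver a stable matching. However, Roth's counterexample has six agents, and it only shows that \emph{some} blocking pair will occur. In a large market, the organizers would gladly accept a few blocking pairs per participant, and they are willing to draw lots. Is there a mechanism for them?

We show that, in large markets, there is none. Even $n^{0.99}$ blocking pairs per participant are not enough.

Our starting point is the study of bribery and control by \citet{BBHN21}. They ask whether computational hardness protects stable matchings from outside manipulation, and they point out that such protection only holds in the worst case. They also propose to read the number of manipulative actions needed to make a matching stable as its distance from stability. For their action \textsl{DeleteAcceptability}, this distance is the number of blocking pairs. We consider manipulation by the agents themselves, against which strategy-proofness gives unconditional protection, and we measure the cost of that protection in their distances.

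\paragraph*{Related Work.}
Deferred acceptance is strategy-proof for the proposing side \citep{DF81,Roth82}. Strategy-proofness for both sides conflicts with stability \citep{Roth82} and also with the combination of individual rationality and Pareto efficiency \citep{AB94}. The conflict fades in certain large random markets if incentives only need to hold approximately \citep{IM05,KP09}. Counting blocking pairs is a standard way to measure instability \citep{EH08}. Further results on bribery and control are due to \citet{BCK24} and \citet{CS25}.

The trade-off between strategy-proofness and stability has so far mainly been explored by computer. \citet{RFLMKP21} observe that it is not understood and search for good mechanisms with neural networks. \citet{Sug25} poses the problem of minimizing instability subject to exact strategy-proofness and treats small markets by linear programming. For deterministic mechanisms and $n=3$, he finds that the optimal worst case is two blocking pairs. The closest result to ours is by \citet{KS26}. They determine the optimal worst case, which is quadratic, for deterministic mechanisms that are weakly \emph{group} strategy-proof on both sides. Their proof, like ours, takes signed sums over preference profiles. For strategy-proofness in Roth's sense, where only single agents deviate, we know of no earlier superlinear lower bound, even for deterministic mechanisms.

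Our proof uses several known ideas. That incentives force probabilities to stay unchanged under swaps goes back to \citet{Gib77}; see also \citet{MS21}. The simulation of comparator circuits by matchings is due to \citet{MS92}; see also \citet{CFL14}. \Cref{lem:uncross} is a version of the duality between catalytic comparator circuits and submodular measures of \citet{RZ21}. Hiding a bit from all low-degree polynomials is known as bounded indistinguishability \citep{BIVW16}. Layered instances that look alike to a restricted observer are familiar from \citet{CFI92} and \citet{KMW16}.

\paragraph*{Our Contributions.}
Our main result (\cref{thm:main}) is a quantitative version of Roth's theorem with the best possible exponent. For every $\delta>0$ and all large~$n$, there is a distribution over instances on which every strategy-proof mechanism leaves at least $n^{2-\delta}$ blocking pairs in expectation. No matching has more than $n^2$ blocking pairs. Hence, up to a factor of~$n^{o(1)}$, no strategy-proof mechanism has a better worst-case guarantee than one that ignores the preferences. The same holds for the distances given by the actions \textsl{Swap}, \textsl{Reorder}, and \textsl{Delete} (\cref{cor:actions}). In contrast, a polynomially small slack in the incentives buys a polynomial saving (\cref{thm:approx}). \Cref{tab:overview} puts these results in context.

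\begin{table}[t]
\centering\small
\begin{tabular}{llll}
\toprule
Incentive requirement & Mechanisms & Blocking pairs & Source\\
\midrule
Strategy-proof, one side & deterministic & $0$ & \citet{DF81}\\
Strategy-proof & deterministic & at least $1$ & \citet{Roth82}\\
Strategy-proof, $n=3$ & deterministic & $2$ & \citet{Sug25}\\
Weakly group strategy-proof & deterministic & $\Theta(n^2)$ & \citet{KS26}\\
\midrule
Strategy-proof & all & $n^{2-o(1)}$ & \cref{thm:main}\\
$n^{-1/4}$-strategy-proof & randomized & $\bigO(n^{7/4}\log n)$ & \cref{thm:approx}\\
\bottomrule
\end{tabular}
\caption{The smallest achievable worst-case (expected) number of blocking pairs. Except in the first row, the incentive requirement applies to both sides.}
\label{tab:overview}
\end{table}

The proof of the lower bound has three ingredients.
\begin{itemize}
\item We show that a strategy-proof mechanism cannot combine information along a cycle of agents (\cref{lem:cycle}). In a suitable random market, it can therefore learn about a hidden property of an agent only through \emph{trees} containing that agent.
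\item We construct comparator circuits in which a constant fraction of the outputs are far from all polynomials of degree less than~$k$, where the constant does not depend on~$k$ (\cref{prop:gadget}). This may be surprising, since comparator circuits cannot copy values and changing one input changes only one output. We obtain the circuits from a Gaussian comparison inequality.
\item We build a market in which every nearly stable matching evaluates about $\log_k n$ such circuits in a row. Each circuit shrinks the population by a constant factor and multiplies the size of the smallest informative tree by~$k$. In the end, many agents are left, but an informative tree would need more agents than the market has.
\end{itemize}

\paragraph*{Organization of the Paper.}
\Cref{sec:prelim} contains the definitions and the lemma on cycles. In \cref{sec:gadget}, we construct the circuits. In \cref{sec:exact}, we build the market and prove the lower bound. \Cref{sec:approx} treats approximate strategy-proofness, and \cref{sec:concl} lists open questions.

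\section{Preliminaries and First Observations}\label{sec:prelim}

We write $[t]=\{1,\dots,t\}$ and $a_+=\max(a,0)$.

\subsection{Stable Marriage and Mechanisms}

There are $n$ men and $n$ women, together called \emph{agents}. A \emph{profile} (or \emph{instance})~$\cP$ gives each agent~$a$ a strict and complete list~$\cP_a$ of the other side. A matching may leave agents unassigned, and every agent prefers any partner to being unassigned. A man and a woman form a \emph{blocking pair} if each prefers the other to his or her situation in the matching.

A \emph{mechanism} maps each profile to a probability distribution over matchings. Let $\pi_{ab}(\cP)=\pi_{ba}(\cP)$ be the probability that it matches $a$ to~$b$. The mechanism is \emph{$\varepsilon$-strategy-proof} if
\begin{equation}\label{eq:sp}
\sum_{b\in S}\pi_{ab}(\cP)\ \ge\ \sum_{b\in S}\pi_{ab}(\cP')-\varepsilon
\end{equation}
for every agent~$a$, all profiles $\cP,\cP'$ that differ only in the list of~$a$, and every prefix~$S$ of~$\cP_a$. It is \emph{strategy-proof} if this holds with $\varepsilon=0$. This is the usual notion for randomized mechanisms \citep{Gib77,RFLMKP21,Sug25}: the truth maximizes expected utility for every utility function that is consistent with the list. For deterministic mechanisms, it is Roth's notion.

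\subsection{Distance from Stability}

We use four of the actions of \citet{BBHN21}. A \textsl{Swap} exchanges two adjacent agents in one list. A \textsl{DeleteAcceptability} action removes one pair from the instance, so that it can no longer block. A \textsl{Reorder} replaces one list by an arbitrary one. A \textsl{Delete} removes one agent and leaves its partner unassigned. For each type of action, the \emph{distance from stability} of a matching is the least number of such actions after which it is stable.

\subsection{Comparator Circuits}

A \emph{comparator circuit}~$C$ has $h$ wires, each carrying a bit, and a sequence of gates. A gate is a pair $(i,i')$ of distinct wires. It puts the conjunction of their two values on wire~$i$ and the disjunction on wire~$i'$. Thus, $C$ computes a map from $\{0,1\}^h$ to $\{0,1\}^h$. Flipping one input of a gate flips exactly one of its outputs, which gives the following.

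\begin{observation}\label{obs:lip}
The Hamming distance of $C(x)$ and $C(x')$ is at most that of $x$ and~$x'$.
\end{observation}

\subsection{Strategy-Proofness and Cycles}

We use strategy-proofness only through the following equalities.

\begin{observation}\label{obs:swap}
In a strategy-proof mechanism, swapping two adjacent agents $b$ and~$c$ in the list of~$a$ changes neither $\pi_{ab}+\pi_{ac}$ nor any $\pi_{ae}$ with $e\notin\{b,c\}$.
\end{observation}

\begin{proof}
If $S$ is a prefix of both lists, then \eqref{eq:sp} applies in both directions, so $\sum_{e\in S}\pi_{ae}$ does not change. The set $\{b,c\}$ and each set $\{e\}$ with $e\notin\{b,c\}$ is the difference of two such prefixes.
\end{proof}

Each probability $\pi_{ab}$ is subject to these equalities at both $a$ and~$b$. This lets us pass them along a path, and we get a strong conclusion when the path runs into itself.

\begin{lemma}\label{lem:cycle}
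Let $v_0,v_1,\dots,v_t$ be distinct agents and let $v_{t+1}=v_j$ for some $1\le j\le t-2$, where $v_i$ and $v_{i+1}$ are always from opposite sides. For each $i\in[t]$, fix two lists of~$v_i$ that differ only in the position of~$v_{i+1}$. Fix one list for every other agent. For $s\in\{-1,1\}^t$, let $\cP^s$ be the profile in which $s_i$ selects the list of~$v_i$. Then every strategy-proof mechanism satisfies
\[
\sum_{s\in\{-1,1\}^t}s_1s_2\cdots s_t\;\pi_{v_0v_1}(\cP^s)=0 .
\]
\end{lemma}

\begin{proof}
For a function~$F$ on profiles, let $\partial_iF$ be the difference of its values at the two lists of~$v_i$, regarded as a function of all other lists. We have to show that $\partial_1\cdots\partial_t\,\pi_{v_0v_1}=0$.

Turn one list of~$v_i$ into the other by moving $v_{i+1}$ one position at a time. By \cref{obs:swap}, only a step in which $v_{i+1}$ passes $v_{i-1}$ can change $\pi_{v_{i-1}v_i}$. If there is no such step, then $\partial_i\pi_{v_{i-1}v_i}=0$. Otherwise, let $\partial_i'$ be the difference across this step. \Cref{obs:swap} gives
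\[
\partial_i\,\pi_{v_{i-1}v_i}=\partial_i'\,\pi_{v_{i-1}v_i}=-\partial_i'\,\pi_{v_iv_{i+1}} .
\]
These identities hold for all lists of the other agents, and differences that belong to distinct agents commute. Applying them for $i=1,\dots,t$ in turn shows that $\partial_1\cdots\partial_t\,\pi_{v_0v_1}$ is zero or equals $(-1)^t\,\partial_1'\cdots\partial_t'\,\pi_{v_tv_j}$. Now $\partial_j'$ swaps $v_{j-1}$ and $v_{j+1}$ in the list of~$v_j$, and $v_t$ is neither of these agents. Hence $\partial_j'\,\pi_{v_tv_j}=0$, again by \cref{obs:swap}.
\end{proof}

\section{Circuits That Hide Their Output}\label{sec:gadget}

In this section, we construct for each~$k$ a comparator circuit with a random input~$x$, together with a random bit~$\sigma_i$ for each wire~$i$. The bit~$\sigma_i$ will be uncorrelated with every polynomial in~$x$ of degree less than~$k$. Nevertheless, it will on average have constant correlation with the output on wire~$i$.

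The high-level idea is as follows. Let the input depend on a hidden point~$\omega$ of a finite set~$\Omega$. Then each wire \emph{carries} a subset of~$\Omega$, namely the set of points for which its value is~$1$, and a gate replaces two sets $S$ and~$T$ by $S\cap T$ and $S\cup T$. In \cref{sec:sets}, we give a condition under which gates can turn one collection of sets into another. In \cref{sec:halfspaces}, we show that they can turn halfspaces, which are close to polynomials of low degree, into random sets, which are not. We assemble the gadget in \cref{sec:assemble}.

\subsection{Circuits Acting on Sets}\label{sec:sets}

A function $f\colon 2^\Omega\to\R$ is \emph{supermodular} if $f(S\cap T)+f(S\cup T)\ge f(S)+f(T)$ for all $S,T\subseteq\Omega$.

\begin{lemma}\label{lem:uncross}
Let $X$ and $Y$ be random subsets of a finite set~$\Omega$ such that $\E f(X)\le\E f(Y)$ for every supermodular~$f$, and let $\gamma>0$. Then there are a comparator circuit~$C$ with some number~$h$ of wires and sets $S_1,\dots,S_h,T_1,\dots,T_h\subseteq\Omega$ such that
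\begin{itemize}
\item[(a)] $C$ maps $(\one_{S_i}(\omega))_{i\in[h]}$ to $(\one_{T_i}(\omega))_{i\in[h]}$ for every $\omega\in\Omega$, and
\item[(b)] for uniformly random $i\in[h]$, the distributions of $S_i$ and $T_i$ are within total variation distance~$\gamma$ of those of $X$ and~$Y$, respectively.
\end{itemize}
\end{lemma}

\begin{proof}
Write the distributions of $X$ and $Y$ as vectors $\xi$ and $\zeta$ indexed by the subsets of~$\Omega$, and let $e_S$ denote the unit vectors. For each pair of incomparable sets $S,T$, let $c_{S,T}=e_{S\cap T}+e_{S\cup T}-e_S-e_T$. A vector has nonnegative inner product with all~$c_{S,T}$ exactly if it is supermodular. In that case, it has nonnegative inner product with $\zeta-\xi$. By Farkas' lemma,
\[
\zeta-\xi=\sum\lambda_{S,T}\,c_{S,T}\qquad\text{for some }\lambda_{S,T}\ge0 .
\]
Fix an integer $B\ge\sum(\lambda_{S,T}+1)$, and let $\Lambda$ be a large integer. Start with $\lceil\Lambda\xi_S\rceil+2B$ wires carrying~$S$, for every $S\subseteq\Omega$. In round $t=1,\dots,\Lambda$, apply for each pair $S,T$ exactly $\lfloor t\lambda_{S,T}\rfloor-\lfloor(t-1)\lambda_{S,T}\rfloor$ gates, each to a wire carrying~$S$ and a wire carrying~$T$.

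The entries of $c_{S,T}$ lie in $\{-1,0,1\}$, and there are at most $B$ pairs. So after $t$ rounds, the number of wires carrying~$S$ exceeds $(\Lambda-t)\xi_S+t\zeta_S$ by at least~$B$ and at most $3B+1$. A round has at most $B$ gates, so the wires needed in the next round are always available. As $B$ does not depend on~$\Lambda$, the cases $t=0$ and $t=\Lambda$ give~(b) for large~$\Lambda$. Part~(a) holds by construction.
\end{proof}

\subsection{From Halfspaces to Random Sets}\label{sec:halfspaces}

We need three classical facts.
\begin{itemize}
\item[(F1)] Let $G$ and $G'$ be centered Gaussian vectors with $\E G_i^2=\E G_i'^2$ and $\E G_iG_j\le\E G_i'G_j'$ for all $i,j$. Let $F$ be smooth and bounded with bounded first and second derivatives, and let $\partial^2F/\partial z_i\partial z_j\ge0$ for $i\ne j$. Then $\E F(G)\le\E F(G')$ \citep{Sle62,Kah86}.
\item[(F2)] An $L$-Lipschitz function on $[-1,1]$ is within uniform distance $\bigO(L/d)$ of a polynomial of degree at most~$d$ (Jackson's theorem; see \citealp{Riv69}).
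\item[(F3)] If $V$ is a vector space of real functions on a finite set~$\Omega$, then there are at most $\sum_{i\le\dim V}\binom{|\Omega|}{i}$ sets of the form $\{\omega:p(\omega)>0\}$ with $p\in V$ \citep{Sau72,Dud78}.
\end{itemize}

Fix $k$ and let $D$ be a large integer. In this subsection, asymptotic notation refers to $D\to\infty$. By Hoeffding's inequality, a point of $\{\pm D^{-1/2}\}^D$ has inner product more than~$1/2$ with at most an $e^{-D/8}$ fraction of this cube. Choosing points greedily, we obtain a set $\Omega\subseteq\R^D$ of unit vectors with
\[
|\Omega|\ge e^{D/8}\qquad\text{and}\qquad\langle\omega,\omega'\rangle\le\tfrac12\quad\text{for all distinct }\omega,\omega'\in\Omega .
\]
Let $g$ be a standard Gaussian vector in~$\R^D$, let $z_0$ and $(z_\omega)_{\omega\in\Omega}$ be independent standard Gaussian variables, and put
\[
X=\{\omega\in\Omega:\langle g,\omega\rangle>0\},\qquad Y=\{\omega\in\Omega:z_0+z_\omega>0\}.
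\]

\begin{lemma}\label{lem:slepian}
We have $\E f(X)\le\E f(Y)$ for every supermodular~$f$.
\end{lemma}

\begin{proof}
The variables $\langle g,\omega\rangle$ have variance~$1$ and covariances at most~$1/2$. The variables $(z_0+z_\omega)/\sqrt2$ have variance~$1$ and covariances exactly~$1/2$. The multilinear extension~$\bar f$ of~$f$ has nonnegative mixed second derivatives on $[0,1]^\Omega$. Let $\Phi$ be the standard normal distribution function. Apply~(F1) to $F(u)=\bar f\bigl((\Phi(su_\omega))_{\omega\in\Omega}\bigr)$ and let $s\to\infty$.
\end{proof}

Let $d=\lceil D^{3/4}\rceil$, and let $\|p\|$ denote the average of $|p|$ over~$\Omega$. For $S\subseteq\Omega$, we define two measures of how well $S$ can be approximated by polynomials in the coordinates of~$\omega$.
\begin{itemize}
\item Let $\err(S)$ be the minimum of $\|\one_S-q\|$ over all polynomials~$q$ of degree at most~$d$ that map $\Omega$ into $[0,1]$. Let $q_S$ attain this minimum.
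\item Let $\dist(S)$ be the minimum of $\|\one_S-p\|$ over the space~$V$ of all functions on~$\Omega$ given by polynomials of degree at most~$kd$.
\end{itemize}
Both values lie in $[0,1]$.

\begin{lemma}\label{lem:degree}
We have $\E\err(X)=o(1)$ and $\E\dist(Y)\ge\frac1{60}-o(1)$.
\end{lemma}

\begin{proof}
Consider $\varphi(u)=\min(1,D^{1/6}u_+)$ on the interval $I=[-2\sqrt D,2\sqrt D]$. After rescaling $I$ to $[-1,1]$, its Lipschitz constant is $2D^{2/3}=o(d)$. By~(F2), some polynomial~$q$ of degree at most~$d$ is within $o(1)$ of~$\varphi$ on~$I$. After an affine correction of size~$o(1)$, we may assume that $q(I)\subseteq[0,1]$. With probability $1-o(1)$, the vector~$g$ has length at most $2\sqrt D$, and then $\omega\mapsto q(\langle g,\omega\rangle)$ maps $\Omega$ into $[0,1]$. For each~$\omega$, we have $\varphi(\langle g,\omega\rangle)=\one_X(\omega)$ unless $0<\langle g,\omega\rangle<D^{-1/6}$, which has probability~$o(1)$. This proves the first claim.

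For the second claim, note that $\dim V\le(D+1)^{kd}=e^{o(D)}=o(|\Omega|)$. As $V$ contains the constants, (F3) shows that there are only $2^{o(|\Omega|)}$ sets of the form $\{p>1/2\}$ with $p\in V$. A set~$T$ with $\dist(T)<1/20$ differs from one of them in fewer than $|\Omega|/10$ points. The binary entropy of $1/10$ is less than $0.47$, so for large~$D$ there are at most $2^{|\Omega|/2}$ such sets~$T$.

Given $z_0$, the set~$Y$ contains each point independently with probability $\Phi(z_0)$. With probability~$1/3$, we have $\Phi(z_0)\in[1/3,2/3]$. In this case, each outcome of~$Y$ has conditional probability at most $(2/3)^{|\Omega|}$, so $\dist(Y)<1/20$ has conditional probability at most $(2\sqrt2/3)^{|\Omega|}=o(1)$.
\end{proof}

\subsection{The Gadget}\label{sec:assemble}

We now feed the circuit with random bits whose means are the polynomials~$q_{S_i}$. By \cref{obs:lip}, this hardly changes the output.

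\begin{proposition}\label{prop:gadget}
For every $k\ge1$, there are a comparator circuit~$C$ with $h$ wires, a finite set~$\Theta$, and maps $x,\sigma\colon\Theta\to\{0,1\}^h$ such that the following holds under the uniform distribution on~$\Theta$, where $y=C(x)$.
\begin{itemize}
\item[(G1)] $\E x_i=1/2$ for all $i\in[h]$.
\item[(G2)] $\E[(2\sigma_i-1)\,p(x)]=0$ for all $i\in[h]$ and all polynomials~$p$ of degree less than~$k$.
\item[(G3)] $\beta:=\frac1h\sum_{i\in[h]}\E[(2\sigma_i-1)\,y_i]\ge\frac1{200}$.
\end{itemize}
\end{proposition}

\begin{proof}
By \cref{lem:degree}, we can choose $D$ such that $\E\dist(Y)-\E\err(X)\ge1/70$. By \cref{lem:slepian}, we can apply \cref{lem:uncross} to $X$ and~$Y$ with $\gamma=1/1000$. This yields a circuit~$C$ and sets $S_i,T_i$ with
\begin{equation}\label{eq:gap}
\frac1h\sum_{i\in[h]}\bigl(\dist(T_i)-\err(S_i)\bigr)\ge\frac1{70}-2\gamma\ge\frac1{100}.
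\end{equation}
Let $\omega$ be uniform in~$\Omega$. By the duality of $\ell_1$ and $\ell_\infty$, there are functions $\psi_i\colon\Omega\to[-1,1]$ with $\E[\psi_i\,p]=0$ for all $p\in V$ and $\E[\psi_i\one_{T_i}]=\dist(T_i)$. Given~$\omega$, draw all bits $x_i$ and $\sigma_i$ independently with
\[
\Pr[x_i=1\mid\omega]=q_{S_i}(\omega),\qquad\Pr[\sigma_i=1\mid\omega]=\tfrac12\bigl(1+\psi_i(\omega)\bigr).
\]

Given~$\omega$, the expectation of a product of fewer than $k$ distinct bits of~$x$ is a product of fewer than $k$ polynomials of degree at most~$d$, so it lies in~$V$. This gives~(G2). The expected Hamming distance of $x$ and $(\one_{S_i}(\omega))_i$ is $\sum_i\err(S_i)$. By \cref{obs:lip}, this also bounds the expected distance of $y$ and $(\one_{T_i}(\omega))_i$. Since $\E[(2\sigma_i-1)\one_{T_i}(\omega)]=\dist(T_i)$, inequality~\eqref{eq:gap} yields $\beta\ge1/100$.

To obtain~(G1), toss a fair coin. On heads, replace $x$ by its complement and $\sigma$ by independent uniform bits. This preserves~(G2) and halves~$\beta$. Finally, for the fixed circuit~$C$, the distributions of $(x,\sigma)$ that satisfy (G1)--(G3) form a rational polytope. We have shown that it is nonempty, so it contains a rational point. A distribution with rational probabilities is the image of the uniform distribution on a finite set~$\Theta$.
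\end{proof}

\section{Exact Strategy-Proofness}\label{sec:exact}

We now construct the random market. Its agents have hidden types, and an agent's own list is independent of all types. The types only determine whether the feelings of two agents for each other agree or disagree. In \cref{sec:reveal}, we show that every nearly stable matching reveals the types of most women in a certain class~$L_r$. In \cref{sec:blind}, we show that no strategy-proof mechanism can do so.

Fix $0<\delta\le1$, choose an integer $k\ge2$ with $\log_k100\le\delta/4$, and take $C,h,\Theta,x,\sigma,y,\beta$ from \cref{prop:gadget}. From now on, $n\to\infty$ and the constants in $\bigO(\cdot)$ may depend on~$\delta$. Let
\[
\mu=\frac1h\sum_{i\in[h]}\Pr[y_i=1,\sigma_i=0],\qquad\text{so that}\qquad\mu+\beta=\frac1h\sum_{i\in[h]}\Pr[y_i=1,\sigma_i=1].
\]
By~(G2), each $\sigma_i$ is unbiased, so $\mu+\beta\le1/2$. We set
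\[
r=\lfloor\log_kn\rfloor+1,\qquad N_j=(2\beta)^j\frac{n}{\ln^2n}\quad(0\le j\le r),\qquad\Delta=n^{1-\delta/3}.
\]
As $2\beta\ge1/100$, we have $N_r\ge n^{1-\delta/4}/(100\ln^2n)$. Thus,
\begin{equation}\label{eq:params}
k^r>n\qquad\text{and}\qquad r\Delta=o(N_r).
\end{equation}

\subsection{The Construction}\label{sec:construction}

\noindent\textbf{Classes and Types.}
The \emph{real} agents are divided into the following fixed classes, whose sizes are rounded up.
\begin{itemize}
\item The \emph{source class} consists of $N_0/2$ men, who all have the same type.
\item For $0\le j\le r$, the \emph{link class}~$L_j$ consists of $N_j$ women. For $j\in[r]$, the \emph{drain class}~$R_j$ consists of $2\mu N_{j-1}$ women. The type of each of these women is a bit.
\item For each \emph{level} $j\in[r]$, there are \emph{circuit classes} with $N_{j-1}/h$ agents each: one \emph{input class} of men for each wire of~$C$, and one class of women and one class of men for each gate. The type of each of these agents is an element of~$\Theta$.
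\end{itemize}
All types are drawn independently and uniformly. There are $\bigO(r)$ classes and hence $o(n)$ real agents. We fill up each side to $n$~agents with \emph{dummies}, and we number all agents in a fixed way.

\medskip\noindent\textbf{Stages.}
A \emph{stage} consists of all pairs between a given set of men and a given set of women. Depending on the types, some of these pairs are \emph{related}. The first stage joins the source class to~$L_0$, and a pair is related if the woman has bit~$1$. Then, for $j=1,\dots,r$, the following stages come in this order.
\begin{itemize}
\item[(a)] One stage joins the input classes of level~$j$ to~$L_{j-1}$. A man of type~$\tau$ in the class of wire~$i$ is related to the women with bit~$x_i(\tau)$. At this point, each wire is \emph{represented} by its input class.
\item[(b)] For each gate $(i,i')$ of~$C$ in turn, there are three stages. They join the women of the gate first to the class representing wire~$i'$, then to the class representing wire~$i$, and then to the men of the gate. A pair is related if the two types are equal. Afterwards, wire~$i'$ is represented by the men of the gate. The classes that represent the wires after the last gate are the \emph{output classes}.
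\item[(c)] One stage joins the output classes to~$R_j$. A man of type~$\tau$ in the class of wire~$i$ is related to the women with bit~$\sigma_i(\tau)$.
\item[(d)] One stage joins the output classes to~$L_j$, with the same rule as in~(c).
\end{itemize}
No pair belongs to two stages. Let $G$ be the graph on the real agents whose edges are the pairs of all stages. It does not depend on the types. For an edge $uv$ of~$G$, let $\rho_{uv}=1$ if the pair is related and $\rho_{uv}=-1$ otherwise. The related pairs of a stage form vertex-disjoint complete bipartite graphs, which we call its \emph{blocks}.

\medskip\noindent\textbf{Preferences.}
Independently for each edge~$uv$ of~$G$, draw a uniform sign $s_{uv}\in\{-1,1\}$ and set $s_{vu}=\rho_{uv}s_{uv}$. We say that $u$ \emph{likes}~$v$ if $s_{uv}=1$. A pair is \emph{mutual} if its agents like each other. So an unrelated pair is never mutual, and given the types, the related pairs are mutual independently with probability~$1/2$. The lists of a real agent~$u$ and a dummy~$z$ are
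\begin{align*}
u&\colon\ \text{agents whom $u$ likes, earlier stages first}\ \succ\ \text{dummies}\ \succ\ \text{all other real agents},\\
z&\colon\ \text{real agents}\ \succ\ \text{dummies},
\end{align*}
where all remaining ties are broken in favor of smaller numbers. This rule defines a profile~$\cP(s)$ for \emph{every} choice of two signs per edge. Flipping~$s_{uv}$ changes only the position of~$v$ in the list of~$u$.

For large~$n$, in every matching at least $n/3$ dummies of each side are not matched to real agents. Hence,
\begin{equation}\label{eq:dummy}
\parbox{0.85\textwidth}{a real agent who prefers the dummies to its own situation is in at least $n/3$ blocking pairs with dummies.}
\end{equation}

\begin{observation}\label{obs:unique}
Every profile~$\cP(s)$ has a unique stable matching.
\end{observation}

\begin{proof}
By~\eqref{eq:dummy}, a stable matching uses only mutual pairs and pairs containing a dummy. Order these pairs as follows: the mutual pairs by stage, then the pairs with one dummy, and then the pairs with two dummies. Within each group, order by the sum of the two numbers. Every agent ranks its pairs in this order. If there were two stable matchings, then a first pair in their symmetric difference would block the matching that does not contain it.
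\end{proof}

We call an outcome of the types and signs \emph{typical} if it has the following two properties.
\begin{itemize}
\item[(T1)] In each class, the number of agents of each type is within~$\Delta$ of the unrounded class size divided by the number of types.
\item[(T2)] Any set of at least $\Delta$ men and any set of at least $\Delta$ women from the same block span at least $\Delta^2/4$ mutual pairs.
\end{itemize}
As $\Delta\ge n^{2/3}$, Hoeffding's inequality shows that (T1) fails with probability~$o(1)$ and that (T2) fails with probability at most $\bigO(r)\,4^ne^{-\Delta^2/8}=o(1)$.

For a matching~$M$, let $\Gamma(M)$ be the number of women in~$L_r$ with bit~$0$ who are matched to a dummy, minus the number of women in~$L_r$ with bit~$1$ who are matched to a dummy.

\subsection{Nearly Stable Matchings Reveal the Types}\label{sec:reveal}

The stable matching is found by going through the stages and matching greedily. Up to small errors, the men of a class representing a wire stay available exactly if the wire has value~$1$ for their type, and the women of a link class stay available exactly if their bit is~$0$. We show that nearly stable matchings behave in the same way. The important point is that errors add up over the levels and are never multiplied.

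\begin{lemma}\label{lem:reveal}
If the outcome is typical and $M$ has fewer than $\Delta^2/4$ blocking pairs, then $\Gamma(M)\ge N_r/2-\bigO(r\Delta)$.
\end{lemma}

\begin{proof}
Call a real agent \emph{spoiled} if it is unassigned or is matched to a real agent by a pair that is not mutual. At least half of the spoiled agents prefer the dummies to their situation. By~\eqref{eq:dummy}, there are at most $3\Delta^2/(2n)\le\Delta$ spoiled agents.

Call a real agent \emph{free} after a stage if $M$ does not match it by a mutual pair of this or an earlier stage. An unspoiled agent who is free after a stage prefers everyone it likes in this stage to its partner. So a mutual pair of this stage between two such agents is blocking. By~(T2), each block therefore has a side with at most $2\Delta$ free agents after the stage. Moreover, the mutual pairs of~$M$ in this stage take equally many free agents from the two sides of a block. This gives the following rule.
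\begin{equation}\label{eq:rule}
\parbox{0.85\textwidth}{If the sides of a block have $a$ and $b$ free agents before its stage, then they have $(a-b)_++\bigO(\Delta)$ and $(b-a)_++\bigO(\Delta)$ free agents after it.}
\end{equation}

Consider the women of~$L_j$ right after their first stage. Let $e_j$ be the number of those who are free and have bit~$1$ or are not free and have bit~$0$. By (T1) and~\eqref{eq:rule}, we have $e_0=\bigO(\Delta)$. We claim that $e_j\le e_{j-1}+\bigO(\Delta)$ for $j\in[r]$.

Let $\nu=N_{j-1}/(h|\Theta|)$. After stage~(a) of level~$j$ and after each gate, let $a_{i,\tau}$ be the number of free men of type~$\tau$ in the class representing wire~$i$. Let $\val_i(\tau)$ be the value of wire~$i$ at the same point of~$C$ on input~$x(\tau)$. We keep track of the error
\[
\mathcal{E}=\sum_{i\in[h],\,\tau\in\Theta}\bigl|a_{i,\tau}-\nu\val_i(\tau)\bigr| .
\]

\emph{Stage (a).} By (G1) and~(T1), each side of each of the two blocks has $N_{j-1}/2+\bigO(\Delta)$ agents, and all men are free before the stage. In the block of bit~$1$, the number of men who cease to be free is at most the number of women who were free. In the block of bit~$0$, by~\eqref{eq:rule}, the number of men who stay free is at most the number of women who were not free, plus~$\bigO(\Delta)$. Hence $\mathcal{E}\le e_{j-1}+\bigO(\Delta)$.

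\emph{Stages (b).} Fix a gate $(i,i')$ and a type~$\tau$, and let $a=a_{i,\tau}$ and $a'=a_{i',\tau}$ before the gate. Both are at most $\nu+\Delta$. We apply~\eqref{eq:rule} three times and omit terms of order~$\bigO(\Delta)$. The first stage leaves $\nu-a'$ free women of type~$\tau$. The second leaves $(a+a'-\nu)_+$ free men on wire~$i$ and $(\nu-a-a')_+$ free women. The third leaves $\min(\nu,a+a')$ free men in the new class of wire~$i'$. So the gate acts as
\[
(a,a')\ \mapsto\ \bigl((a+a'-\nu)_+,\ \min(\nu,a+a')\bigr).
\]
On $\{0,\nu\}^2$, this map is the comparator gate scaled by~$\nu$. Its two coordinates are nondecreasing functions of $a+a'$ and add up to $a+a'$, so it does not increase $\ell_1$-distances. Thus, each gate increases~$\mathcal{E}$ by~$\bigO(\Delta)$. As $C$ is fixed, we still have $\mathcal{E}\le e_{j-1}+\bigO(\Delta)$ after the last gate.

\emph{Stages (c) and (d).} Before stage~(c), the block of bit~$b$ contains $(\mu+b\beta)N_{j-1}+\epsilon_b$ free men, where $|\epsilon_0|+|\epsilon_1|\le\mathcal{E}$. It contains $\mu N_{j-1}+\bigO(\Delta)$ women of~$R_j$. Recall that $\beta N_{j-1}=N_j/2$. So after stage~(c), the number of its free men is within $|\epsilon_b|+\bigO(\Delta)$ of $bN_j/2$. In stage~(d), the same men meet $N_j/2+\bigO(\Delta)$ women of~$L_j$. At most $|\epsilon_0|+\bigO(\Delta)$ women with bit~$0$ cease to be free, and at most $|\epsilon_1|+\bigO(\Delta)$ women with bit~$1$ stay free. This proves the claim.

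It follows that $e_r=\bigO(r\Delta)$. The class~$L_r$ occurs in only one stage, so an unspoiled woman in~$L_r$ is matched to a dummy exactly if she is free after this stage. The lemma now follows from~(T1).
\end{proof}

\subsection{Strategy-Proof Mechanisms Do Not}\label{sec:blind}

We first show that no tree in~$G$ carries information about the bit of a woman in~$L_r$. For a tree $T\subseteq G$ with root~$u$, define a function of the type of~$u$ by
\[
f_T(\tau)=\E\Bigl[\,\prod_{vw\in E(T)}\rho_{vw}\ \Bigm|\ u\text{ has type }\tau\Bigr].
\]
Let the \emph{weight}~$\wt(T)$ be the number of agents of the source class in~$T$.

\begin{lemma}\label{lem:trees}
Let $T\subseteq G$ be a tree with root~$u$ and $\wt(T)<k^j$.
\begin{itemize}
\item[(i)] If $u$ is in a circuit class of level~$j$, then $f_T(\tau)$ is a polynomial in~$x(\tau)$ of degree at most $\wt(T)/k^{j-1}$.
\item[(ii)] If $u$ is in $L_j$ or~$R_j$, then $f_T$ is constant.
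\end{itemize}
\end{lemma}

\begin{proof}
We prove both parts for all~$j$ by induction on the number of vertices. For a single vertex, $f_T=1$. Otherwise, let $T_v$ be the subtree rooted at a child~$v$ of~$u$, and let $\tau_v$ be the type of~$v$. As the types are independent, $f_T$ is the product over all children~$v$ of the factors
\[
g_v(\tau)=\E\bigl[\rho_{uv}\,f_{T_v}(\tau_v)\bigm|u\text{ has type }\tau\bigr].
\]

(i) The weights of the subtrees add up to $\wt(T)$. So it suffices to show that each~$g_v$ is a polynomial in~$x(\tau)$ of degree at most $\wt(T_v)/k^{j-1}$. There are three cases.
\begin{itemize}
\item If $v$ is in a circuit class, then this class has level~$j$ and $g_v(\tau)=\frac2{|\Theta|}f_{T_v}(\tau)-\E f_{T_v}$. Part~(i) for~$T_v$ gives the bound.
\item If $v\in L_j\cup R_j$, then $f_{T_v}$ is constant by~(ii). As the bit of~$v$ is uniform, $g_v=0$.
\item If $v\in L_{j-1}$, then $u$ is in the input class of some wire~$i$, and $g_v$ depends only on~$x_i(\tau)$. So $g_v$ has degree at most~$1$, which suffices if $\wt(T_v)\ge k^{j-1}$. Otherwise, $f_{T_v}$ is constant by~(ii), and again $g_v=0$.
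\end{itemize}

(ii) Let $b$ be the bit of~$u$. We show that $g_v=0$ for every child~$v$. The child cannot be in the source class, since then $j=0$ and $\wt(T)\ge1$. Two cases remain.
\begin{itemize}
\item If $v$ is in the output class of wire~$i$ at level~$j$, then $\rho_{uv}=(2b-1)(2\sigma_i(\tau_v)-1)$. By~(i), $f_{T_v}$ has degree less than~$k$. So $g_v=0$ by~(G2).
\item If $v$ is in the input class of wire~$i$ at level~$j+1$, then $\rho_{uv}=(2b-1)(2x_i(\tau_v)-1)$. By~(i), $f_{T_v}$ has degree at most $\wt(T_v)/k^j<1$ and is thus constant. So $g_v=0$ by~(G1).\qedhere
\end{itemize}
\end{proof}

By \cref{lem:cycle}, trees are all that a strategy-proof mechanism can use.

\begin{lemma}\label{lem:blind}
If $M$ is the output of a strategy-proof mechanism on the random profile, then $\E\,\Gamma(M)=0$.
\end{lemma}

\begin{proof}
Fix a woman $v\in L_r$, whose bit we call~$b_v$, and a dummy man~$z$. It suffices to show that
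\begin{equation}\label{eq:blind}
\E\bigl[(1-2b_v)\,\pi_{zv}(\cP(s))\bigr]=0 .
\end{equation}
Replace each edge of~$G$ by two opposite arcs. As a function of arbitrary signs on the arcs, $\pi_{zv}(\cP(s))$ has a multilinear expansion
\[
\pi_{zv}(\cP(s))=\sum_Jc_J\,s^J,\qquad\text{where }s^J=\prod_{(u,w)\in J}s_{uw}
\]
and $J$ ranges over all sets of arcs. The coefficient~$c_J$ is the average of $s^J\pi_{zv}(\cP(s))$ over all sign vectors. We show that no~$J$ contributes to~\eqref{eq:blind}.

If $J$ contains exactly one of the two arcs of some edge, then $s^J$ has expectation zero given the types. So let $J$ consist of both arcs of each edge of a graph $H\subseteq G$. In our random market, we then have $s^J=\prod_{uw\in E(H)}\rho_{uw}$. Let $T$ be the connected component of~$v$ in~$H$, which may consist of $v$ alone.

Suppose that $T$ is a tree, and root it at~$v$. We have $\wt(T)\le n<k^r$ by~\eqref{eq:params}, so $f_T$ is constant by \cref{lem:trees}. The other components of~$H$ involve only types of agents outside~$T$. Hence $\E[(1-2b_v)s^J]=0$.

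Suppose that $T$ contains a cycle. Follow a shortest path from~$v$ to this cycle and then go around it. This gives distinct agents $v_1=v,v_2,\dots,v_t$ and $v_{t+1}=v_j$ with $1\le j\le t-2$ such that $J$ contains the arc $(v_i,v_{i+1})$ for each $i\in[t]$. Put $v_0=z$, and fix the signs of all other arcs arbitrarily. The sign of $(v_i,v_{i+1})$ only affects the position of~$v_{i+1}$ in the list of~$v_i$. By \cref{lem:cycle}, the sum of $s^J\pi_{zv}(\cP(s))$ over these $t$ signs is zero. Hence $c_J=0$.
\end{proof}

\subsection{The Lower Bound}

Combining \cref{lem:reveal,lem:blind}, we obtain our main result.

\begin{theorem}\label{thm:main}
For every $\delta>0$ and all sufficiently large~$n$, there is a distribution over \textsc{Stable Marriage} instances with $n$ men and $n$ women on which the output of every strategy-proof mechanism has at least $n^{2-\delta}$ blocking pairs in expectation. All these instances have complete lists and a unique stable matching.
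\end{theorem}

\begin{proof}
We may assume that $\delta\le1$ and use the distribution from \cref{sec:construction}. Uniqueness is \cref{obs:unique}. Suppose that the output~$M$ of a strategy-proof mechanism has fewer than $\Delta^2/40$ blocking pairs in expectation. By Markov's inequality, with probability at least $9/10-o(1)$, the outcome is typical and $M$ has fewer than $\Delta^2/4$ blocking pairs. In this case, $\Gamma(M)\ge(1/2-o(1))N_r$ by \cref{lem:reveal} and~\eqref{eq:params}. In any case, $\Gamma(M)\ge-\lceil N_r\rceil$. Thus,
\[
\E\,\Gamma(M)\ge\Bigl(\frac9{20}-\frac1{10}-o(1)\Bigr)N_r>0,
\]
where the $o(1)$ term does not depend on the mechanism. This contradicts \cref{lem:blind}. So the expected number of blocking pairs is at least $\Delta^2/40=n^{2-2\delta/3}/40\ge n^{2-\delta}$.
\end{proof}

A \textsl{Swap} or \textsl{DeleteAcceptability} action removes at most one blocking pair, and a \textsl{Reorder} or \textsl{Delete} action removes at most~$n$. This gives the following.

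\begin{corollary}\label{cor:actions}
For every $\delta>0$ and all sufficiently large~$n$, every strategy-proof mechanism has an instance on which the expected distance from stability of its output is at least $n^{2-\delta}$ for \textsl{Swap} and \textsl{DeleteAcceptability}, and at least $n^{1-\delta}$ for \textsl{Reorder} and \textsl{Delete}.
\end{corollary}

All four exponents are optimal, since every matching that assigns all agents has distance at most~$n^2$ for the first two actions and at most~$n$ for the last two.

\begin{remark}
When the stable matching is unique, no single agent can gain by lying to a stable mechanism \citep{DGS87}. So on the instances of \cref{thm:main}, deferred acceptance is stable and gives nobody a reason to lie. The blocking pairs are caused entirely by the need to be strategy-proof on other instances as well. The theorem also applies to mechanisms for incomplete lists or many-to-one markets, since these can be restricted to our setting.
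\end{remark}

\section{Approximate Strategy-Proofness}\label{sec:approx}

\Cref{lem:cycle} relies on exact equalities. We now show that \cref{thm:main} indeed fails once lies may yield a polynomially small gain. The analysis adapts the rejection-chain argument of \citet{IM05}. Here, the randomness comes from the mechanism, and the preferences are arbitrary.

Let $p=n^{-3/4}$ and $\eta=n^{-1/2}$. The mechanism works as follows.
\begin{enumerate}
\item \emph{Sample} each man-woman pair independently with probability~$p$.
\item Mark each sampled pair independently with probability~$\eta$ as a \emph{stop}.
\item Run men-proposing deferred acceptance on the sampled pairs. A man who reaches a stop in his list makes no further proposal and stays unassigned.
\end{enumerate}

\begin{theorem}\label{thm:approx}
This mechanism is $n^{-1/4}$-strategy-proof, and on every instance its output has $\bigO(n^{7/4}\log n)$ blocking pairs in expectation.
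\end{theorem}

\begin{proof}
Let $Q$ be the set of men who belong to a stop. It does not depend on the lists, and it contains each man with probability at most $np\eta=n^{-1/4}$.

\emph{Men.} Fix the random choices. A man outside~$Q$ takes part in ordinary deferred acceptance, where the lists of the others do not depend on his own. So he cannot gain by lying \citep{DF81,Roth82}.

\emph{Women.} Fix a woman~$w$. Let $A$ be the set of men who propose to her if she rejects everyone. It does not depend on the order in which proposals and rejections are carried out \citep{MW71}. Whatever list $w$ reports, we can continue the finished run by letting her reject her partner and all later proposers. The men who have proposed to her by the end are exactly those in~$A$. In particular, no report gives her a partner outside~$A$. Hence she can gain only if the continuation of the truthful run brings her a new proposal.

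Reveal the status of a pair only when its man reaches it. In the continuation, at most one man is active at any time. In each step, he goes down his list to his next sampled pair. Given the past, this leads to a proposal to~$w$ with probability at most~$p$. With probability at least~$\eta$, he finds a stop or no sampled pair, and the run ends. So the expected number of steps is at most~$1/\eta$, and $w$ receives a new proposal with probability at most $p/\eta=n^{-1/4}$.

\emph{Blocking pairs.} The men in~$Q$ are in at most $n\,\E|Q|\le n^{7/4}$ blocking pairs in expectation. No sampled pair with a man outside~$Q$ blocks the output. Now fix a matching and a set of men such that at least $4n\ln n/p$ blocking pairs avoid this set. The probability that none of them is sampled is at most~$n^{-4n}$. For $n\ge2$, there are at most $(n+1)^n2^n\le n^{3n}$ choices of the matching and the set. So with probability at least $1-n^{-n}$, the men outside~$Q$ are in fewer than $4n^{7/4}\ln n$ blocking pairs.
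\end{proof}

\section{Conclusion}\label{sec:concl}

We have shown that the conflict found by Roth grows almost as fast as the number of pairs: in the worst case, strategy-proofness for both sides costs $n^{2-o(1)}$ blocking pairs, even with randomization. A small slack in the incentives lowers the exponent.

Several questions remain. Our bound is asymptotic. The circuits of \cref{prop:gadget} are very large, we have not estimated the $o(1)$ term, and the proof gives no useful bound for markets of practical size. Smaller circuits would improve this. For deterministic mechanisms, we do not know whether the bound can be raised to $\Omega(n^2)$, as it can under weak group strategy-proofness \citep{KS26}. We also see no reason to believe that the exponent $7/4$ in \cref{thm:approx} is optimal. Finally, \cref{obs:swap} fails for mechanisms that ask for numerical utilities, and it would be interesting to know whether these can be exactly truthful with polynomially fewer blocking pairs.

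\begin{thebibliography}{99}\small

\bibitem[Alcalde and Barber\`a(1994)]{AB94}
J.~Alcalde and S.~Barber\`a. Top dominance and the possibility of strategy-proof stable solutions to matching problems. \emph{Economic Theory}, 4:417--435, 1994.

\bibitem[B\'erczi et~al.(2024)]{BCK24}
K.~B\'erczi, G.~Cs\'aji, and T.~Kir\'aly. Manipulating the outcome of stable marriage and roommates problems. \emph{Games and Economic Behavior}, 147:407--428, 2024.

\bibitem[Boehmer et~al.(2021)]{BBHN21}
N.~Boehmer, R.~Bredereck, K.~Heeger, and R.~Niedermeier. Bribery and control in stable marriage. \emph{Journal of Artificial Intelligence Research}, 71:993--1048, 2021. arXiv:2007.04948.

\bibitem[Bogdanov et~al.(2016)]{BIVW16}
A.~Bogdanov, Y.~Ishai, E.~Viola, and C.~Williamson. Bounded indistinguishability and the complexity of recovering secrets. In \emph{Proceedings of CRYPTO}, 2016.

\bibitem[Cai et~al.(1992)]{CFI92}
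J.-Y.~Cai, M.~F\"urer, and N.~Immerman. An optimal lower bound on the number of variables for graph identification. \emph{Combinatorica}, 12:389--410, 1992.

\bibitem[Chen and Schlotter(2025)]{CS25}
J.~Chen and I.~Schlotter. Control and bribery in stable marriage and stable roommates: A complete complexity landscape. arXiv:2502.01215, 2025.

\bibitem[Cook et~al.(2014)]{CFL14}
S.~A.~Cook, Y.~Filmus, and D.~T.~M.~L\^e. The complexity of the comparator circuit value problem. \emph{ACM Transactions on Computation Theory}, 6(4), 2014.

\bibitem[Demange et~al.(1987)]{DGS87}
G.~Demange, D.~Gale, and M.~Sotomayor. A further note on the stable matching problem. \emph{Discrete Applied Mathematics}, 16:217--222, 1987.

\bibitem[Dubins and Freedman(1981)]{DF81}
L.~E.~Dubins and D.~A.~Freedman. Machiavelli and the Gale--Shapley algorithm. \emph{American Mathematical Monthly}, 88:485--494, 1981.

\bibitem[Dudley(1978)]{Dud78}
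R.~M.~Dudley. Central limit theorems for empirical measures. \emph{Annals of Probability}, 6:899--929, 1978.

\bibitem[Eriksson and H\"aggstr\"om(2008)]{EH08}
K.~Eriksson and O.~H\"aggstr\"om. Instability of matchings in decentralized markets with various preference structures. \emph{International Journal of Game Theory}, 36:409--420, 2008.

\bibitem[Gale and Shapley(1962)]{GS62}
D.~Gale and L.~S.~Shapley. College admissions and the stability of marriage. \emph{American Mathematical Monthly}, 69:9--15, 1962.

\bibitem[Gibbard(1977)]{Gib77}
A.~Gibbard. Manipulation of schemes that mix voting with chance. \emph{Econometrica}, 45:665--681, 1977.

\bibitem[Immorlica and Mahdian(2005)]{IM05}
N.~Immorlica and M.~Mahdian. Marriage, honesty, and stability. In \emph{Proceedings of SODA}, 2005.

\bibitem[Kahane(1986)]{Kah86}
J.-P.~Kahane. Une in\'egalit\'e du type de Slepian et Gordon sur les processus gaussiens. \emph{Israel Journal of Mathematics}, 55:109--110, 1986.

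\bibitem[Kojima and Pathak(2009)]{KP09}
F.~Kojima and P.~A.~Pathak. Incentives and stability in large two-sided matching markets. \emph{American Economic Review}, 99:608--627, 2009.

\bibitem[Kuhn et~al.(2016)]{KMW16}
F.~Kuhn, T.~Moscibroda, and R.~Wattenhofer. Local computation: Lower and upper bounds. \emph{Journal of the ACM}, 63(2), 2016.

\bibitem[Kuwahara and Sugano(2026)]{KS26}
K.~Kuwahara and T.~Sugano. The limits of stability under group strategy-proofness. arXiv:2612.04968, 2026.

\bibitem[Mayr and Subramanian(1992)]{MS92}
E.~W.~Mayr and A.~Subramanian. The complexity of circuit value and network stability. \emph{Journal of Computer and System Sciences}, 44:302--323, 1992.

\bibitem[McVitie and Wilson(1971)]{MW71}
D.~G.~McVitie and L.~B.~Wilson. The stable marriage problem. \emph{Communications of the ACM}, 14:486--490, 1971.

\bibitem[Mennle and Seuken(2021)]{MS21}
T.~Mennle and S.~Seuken. Partial strategyproofness: Relaxing strategyproofness for the random assignment problem. \emph{Journal of Economic Theory}, 191, 2021.

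\bibitem[Ravindranath et~al.(2021)]{RFLMKP21}
S.~S.~Ravindranath, Z.~Feng, S.~Li, J.~Ma, S.~D.~Kominers, and D.~C.~Parkes. Deep learning for two-sided matching. arXiv:2107.03427, 2021.

\bibitem[Rivlin(1969)]{Riv69}
T.~J.~Rivlin. \emph{An Introduction to the Approximation of Functions}. Blaisdell, 1969.

\bibitem[Robere and Zuiddam(2021)]{RZ21}
R.~Robere and J.~Zuiddam. Amortized circuit complexity, formal complexity measures, and catalytic algorithms. In \emph{Proceedings of FOCS}, pages 759--769, 2021.

\bibitem[Roth(1982)]{Roth82}
A.~E.~Roth. The economics of matching: Stability and incentives. \emph{Mathematics of Operations Research}, 7:617--628, 1982.

\bibitem[Sauer(1972)]{Sau72}
N.~Sauer. On the density of families of sets. \emph{Journal of Combinatorial Theory, Series A}, 13:145--147, 1972.

\bibitem[Slepian(1962)]{Sle62}
D.~Slepian. The one-sided barrier problem for Gaussian noise. \emph{Bell System Technical Journal}, 41:463--501, 1962.

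\bibitem[Sugano(2025)]{Sug25}
T.~Sugano. Minimizing instability in strategy-proof matching mechanism using a linear programming approach. arXiv:2502.12431, 2025.

\end{thebibliography}

\end{document}
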